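\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amsfonts, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\ZPP}{\mathsf{ZPP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\Bin}{\mathrm{Bin}}

\numberwithin{equation}{section}

\usepackage{hyperref}

\begin{document}
\title{Hardness of directed routing at large loads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If terminal pairs in an $n$-vertex network can be routed with congestion $B\ge \log n$, randomized rounding routes them with congestion $B+O(\sqrt{B\log n})$. In directed graphs this method is known to be optimal when $B$ is small, but the known lower bounds stop at an additive error of order $\log n/\log\log n$. We prove that the error of randomized rounding is optimal up to a constant factor at every load from $1$ to a fixed power of $n$, even in acyclic graphs, unless $\NP=\ZPP$. For $B=1$ this gives the tight $\Omega(\log n/\log\log n)$ hardness of congestion minimization by a reduction of polynomial size. As an application, we obtain tight hardness for routing as many pairs as possible under large edge capacities. In particular, capacity of order $\ve^{-2}\log n$, which has long been known to suffice for a $(1-\ve)$-approximation, is also necessary.
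\end{abstract}

\maketitle

\section{Introduction}
Randomized rounding was invented by Raghavan and Thompson \cite{rt87} to solve a routing problem. We begin by recalling that problem. An instance consists of a directed graph with $n$ vertices and a list of source--sink pairs. A \emph{routing} selects some of the pairs, which it is said to \emph{serve}, and gives each of them a directed path from its source to its sink. It is \emph{complete} if it serves every pair. The \emph{load} of an edge is the number of chosen paths that use it, and the \emph{congestion} of the routing is the largest load. There are two standard objectives. In \emph{congestion minimization}, one seeks a complete routing of least congestion, and we write $\opt$ for this least value. In \emph{throughput maximization} with capacity $B$, one seeks a routing of congestion at most $B$ that serves as many pairs as possible. For $B=1$ this is the edge-disjoint paths problem.

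The algorithm of \cite{rt87} solves the multicommodity flow relaxation and draws a path for each pair independently from the resulting flow. If $\opt\le B$, it finds a complete routing with congestion $B+O(\Delta_n(B))$, where
\begin{equation}\label{delta}
\Delta_n(B):=\frac{\ln n}{\ln\bigl(1+\sqrt{(\ln n)/B}\bigr)}\,.
\end{equation}
This error has order $\log n/\log\log n$ when $B=1$, and order $\sqrt{B\log n}$ when $B\ge\ln n$. Raghavan \cite{rag88} made the algorithm deterministic. For throughput maximization, variants of the method achieve the ratio $n^{O(1/B)}$ for small capacities and $1+O(\sqrt{(\log n)/B})$ for large ones; see \cite{rag88, bs00, ks04}.

A long line of work asks whether these guarantees can be improved in directed graphs. Fortune, Hopcroft and Wyllie \cite{fhw80} showed that it is $\NP$-hard to tell congestion one from congestion two, and Guruswami et al.~\cite{gkrsy03} proved polynomial hardness for edge-disjoint paths. For congestion minimization, Chuzhoy and Naor \cite{cn06} obtained a hardness factor of $\Omega(\log\log n)$, and Andrews and Zhang \cite{az08} raised it to $\Omega(\log^{1-\ve}n)$, both through reductions of superpolynomial size. The strongest results that we know are those of Chuzhoy, Guruswami, Khanna and Talwar \cite{cgkt07}, which appeared earlier in \cite{ck06, gt06}. Assume that $\NP$ has no randomized algorithms running in time $n^{O(\log\log n)}$. They showed that, for some $\alpha_0>0$ and every $B\le\alpha_0\log n/\log\log n$, it is hard to serve an $n^{-\Omega(1/B)}$ fraction of the pairs with congestion $B$, even if all pairs can be served by edge-disjoint paths. Consequently, the additive error in congestion minimization must be at least of order $\log n/\log\log n$.

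These theorems describe networks in which the optimum sends few paths through each edge. They leave open the regime in which randomized rounding gives its best approximation ratios, where the load is at least logarithmic. There the algorithm loses $\sqrt{B\log n}$, while the lower bound remains at $\log n/\log\log n$. As far as we know, even a polynomial-time approximation scheme for capacity $B=\lceil\ln n\rceil$ had not been excluded. Neither had an algorithm with congestion $\opt+O(\log n)$ on all instances. The requirement $B=\Omega(\ve^{-2}\log n)$ is familiar from many packing problems, and in online versions it can be necessary for lack of information \cite{awy14}. That argument does not apply to an algorithm that sees the whole input.

This paper closes the gap for all loads up to a fixed power of $n$. The result on congestion is stated in Section \ref{mainsec}, and its consequences for throughput in Section \ref{appsec}.

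Several ingredients of the proof come from earlier work. We start from the Label Cover hardness of Dinur and Steurer \cite{ds14}, which builds on Moshkovitz and Raz \cite{mr10}. The use of random set systems to turn inconsistent labels into independent events goes back to the partition systems of Feige \cite{feige98}. Barman et al.~\cite{bfgg22} and Paccagnan and Gairing \cite{pg21} used this idea to obtain Poisson-type thresholds for covering problems and for congestion games with fixed cost functions. Our network is a layered lattice in which each pair follows its own increment vector, as in \cite{cgkt07}. Convexity rules out unintended paths, as in the constructions of Behrend \cite{behrend46}, Hesse \cite{hesse03}, and Coppersmith and Elkin \cite{ce06}. Finally, a hardness result of square-root type was proved by Charikar, Newman and Nikolov \cite{cnn11} for the discrepancy of set systems, where there is no network to construct. We do not use their theorem.

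\section{Main result}\label{mainsec}
Throughout, $B=B(n)$ is a positive integer that can be computed in time polynomial in $n$. Inequalities imposed on $B(n)$ need only hold for large $n$.

\begin{thm}\label{mainthm}
There is an absolute constant $c>0$ such that the following holds whenever $B\le n^c$. Unless $\NP=\ZPP$, no deterministic polynomial-time algorithm, given a routing instance on a directed acyclic graph with $n$ vertices, can distinguish between these two cases:
\begin{enumerate}[\textup{(}a\textup{)}]
\item There is a complete routing with congestion at most $B$.
\item Every routing that serves at least a fraction $1-c\min\{1,\sqrt{(\ln n)/B}\}$ of the pairs has congestion greater than $B+c\,\Delta_n(B)$.
\end{enumerate}
No bounded-error randomized polynomial-time algorithm can distinguish between them unless $\NP=\RP$.
\end{thm}

\noindent{\it \underline{Remarks}}
\begin{enumerate}[1.]
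\item Randomized rounding achieves congestion $B+6\Delta_n(B)$ in case (a); see Lemma \ref{app3}. So the best additive error attainable in polynomial time has order exactly $\Delta_n(B)$, for every $B$ in the stated range.
\item Theorem \ref{mainthm} goes beyond \cite{cgkt07, ck06} in three respects:
\begin{enumerate}[(i)]
\item For $B\ge\ln n$, the lower bound on the additive error rises from order $\log n/\log\log n$ to order $\sqrt{B\log n}$. At $B=\lfloor n^c\rfloor$ this is a power of $n$.
\item At $B=\lceil\ln n\rceil$, congestion cannot be approximated within some constant factor greater than one, even by an algorithm that may discard a small constant fraction of the pairs.
\item The reduction has polynomial size. In particular, the $\Omega(\log n/\log\log n)$ hardness of congestion minimization now follows from $\NP\ne\ZPP$.
\end{enumerate}
\item The same instances give the same result when loads are counted on vertices.
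\item Some upper restriction on $B$ is unavoidable. A basic solution of the path formulation of the flow relaxation splits at most as many pairs as there are edges, so congestion $\opt+n^2$ is always attainable. We have not tried to optimize $c$.
\item The reduction is randomized, and we do not know whether the assumption can be weakened to $\mathsf{P}\ne\NP$. The proof also depends on the directions of the edges. It gives nothing for undirected graphs, for which see \cite{acgktz10}.
\end{enumerate}
Theorem \ref{mainthm} is proved in Section \ref{proofsec}. The results of the next section are proved in Section \ref{corsec}.

\section{Application to throughput maximization}\label{appsec}
Define
\[
\Lambda_n(B):=\max\biggl\{\frac{\ln n}{B},\ \sqrt{\frac{\ln n}{B}}\biggr\}\,.
\]
The two guarantees for throughput maximization quoted in the introduction can be written together as the approximation ratio $\exp(O(\Lambda_n(B)))$; a proof is recalled in Lemma \ref{app3}. The lower bound of \cite{cgkt07} matches this ratio for $B\le\alpha_0\log n/\log\log n$. The next theorem matches it for the larger capacities.

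\begin{thm}\label{thru}
The constant $c$ of Theorem \ref{mainthm} can be chosen so that the following also holds. Fix any $\alpha>0$, and suppose that
\[
\frac{\alpha\ln n}{\ln\ln n}\le B\le n^c\,.
\]
Unless $\NP=\ZPP$, no deterministic polynomial-time algorithm, given a routing instance on a directed acyclic graph with $n$ vertices, can distinguish case \textup{(a)} of Theorem \ref{mainthm} from the following case:
\begin{enumerate}[\textup{(}a\textup{)}]
\setcounter{enumi}{2}
\item Every routing with congestion at most $B$ serves less than a fraction $\exp(-c\,\Lambda_n(B))$ of the pairs.
\end{enumerate}
No bounded-error randomized polynomial-time algorithm can do so unless $\NP=\RP$.
\end{thm}

Together with \cite{cgkt07}, and under the stronger complexity assumption made there, this shows that the best approximation ratio is $\exp(\Theta(\Lambda_n(B)))$ for every capacity $1\le B\le n^c$. The following corollary locates the load at which each of the two problems becomes approximable to a given accuracy.

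\begin{cor}\label{epscor}
Let $B$ be as in Theorem \ref{thru}, and let $\ve\in(0,1/2]$, possibly depending on $n$. Consider the following two tasks:
\begin{enumerate}[(i)]
\item Given an instance with $\opt\le B$, find a complete routing with congestion at most $(1+\ve)B$.
\item Given any instance, find a routing with congestion at most $B$ that serves at least $1-\ve$ times as many pairs as the best such routing.
\end{enumerate}
If $B\ge100\,\ve^{-2}\ln n$, then randomized rounding performs the first task with probability at least $1-1/n$, and the second in expectation. If $B\le (c^2/4)\,\ve^{-2}\ln n$, then neither task can be performed in deterministic polynomial time unless $\NP=\ZPP$.
\end{cor}

\section{Proof of Theorem \ref{mainthm}}\label{proofsec}
The proof has two parts. First we construct a random \emph{test}, which describes the paths that share one edge. A satisfying labeling passes every test with load at most $B$. If there is no good labeling, then every assignment of labels gives the load random fluctuations at least as large, in convex order, as those of a binomial variable. Next we place independent tests at the points of a lattice. Each pair makes only one choice, but its line passes through many lattice points. So there are enough tests for their average to be close to its expectation for all routings at once.

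An instance of Label Cover consists of a bipartite multigraph $(U,V,F)$ with no isolated vertices, two alphabets $\Sigma$ and $\Gamma$, and a map $\pi_e:\Sigma\to\Gamma$ for each edge $e\in F$. A labeling $\sigma:U\to\Sigma$, $\sigma':V\to\Gamma$ satisfies $e=(u,v)$ if $\pi_e(\sigma(u))=\sigma'(v)$. The \emph{value} of the instance is the largest fraction of edges satisfied by a labeling. Let
\[
M:=\max\{|F|,|\Sigma|,|\Gamma|\}\,,\qquad L:=\ln M\,.
\]

\begin{thm}[Dinur and Steurer {\cite[Corollary 1.4]{ds14}}]\label{lc}
For every constant $\gamma>0$, it is $\NP$-hard to distinguish instances of value $1$ from instances of value at most $L^{-\gamma}$.
\end{thm}

In \cite{ds14}, the edges may be weighted and the maps may be partial. This makes no difference. To remove weights, round the normalized weights down to multiples of $1/(2|F|)$ and use parallel edges, which at most doubles the value. To make the maps total, replace each edge by $M$ copies, add new labels $\star_1,\ldots,\star_M$ to $\Gamma$, and let the $i$th copy send all labels outside its domain to $\star_i$. This adds at most $1/M$ to the value. Both steps preserve value $1$ and have polynomial size, so their effect is absorbed by increasing $\gamma$.

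Fix a Label Cover instance. We may assume that $M$ exceeds any given constant. Our graph will have $n=M^{C_0}$ vertices, where $C_0\ge2$ is an absolute integer constant determined below. We will take $c\le1/C_0$, so that $B=B(n)\le M$. Put
\[
D:=M^3\,,\qquad \eta:=M^{-100}\,,\qquad R:=D^3/\eta\,.
\]
For each $u\in U$, create $R\deg(u)$ \emph{copies} of $u$. The total number of copies is $N:=R|F|$, and we number them $1,\ldots,N$.

Generate a random list of \emph{entries} $(j,a)\in[N]\times\Sigma$ in $B$ independent rounds. Round $i$ proceeds as follows, with fresh randomness for every choice.
\begin{enumerate}[1.]
\item Choose $v_i\in V$ with probability $\deg(v_i)/|F|$.
\item For each $b\in\Gamma$, choose a uniformly random edge $e=(u,v_i)$ incident to $v_i$.
\item For this $b$ and this $e$, and for each $a\in\pi_e^{-1}(b)$, choose a uniformly random copy $j$ of $u$, and append $(j,a)$ to the list.
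\end{enumerate}
The list has at most $B|\Gamma||\Sigma|\le D$ entries. If no copy $j$ occurs twice in it, the \emph{test} $\tau$ is the set of its entries. Otherwise $\tau$ is the empty set. Given the choices in steps 1 and 2, the copies are independent, and each is uniform on a set of size at least $R$. Hence
\begin{equation}\label{collide}
\pp(\text{some copy occurs twice})\le D^2/R=\eta/D\,.
\end{equation}

An \emph{assignment} is a map $w:[N]\to\Sigma\cup\{\bot\}$, where $\bot$ will indicate a pair that is not served. Let $r(w)$ be the fraction of $j$ with $w(j)\ne\bot$. Let $X(w)$ be the number of entries $(j,a)$ of the list with $w(j)=a$, and let $\ell(w,\tau)$ be the number of such entries in $\tau$. For $t\ge0$, define
\[
\Phi_t(w):=\ee(X(w)-t)_+\,.
\]
Since $X(w)\le D$, inequality \eqref{collide} gives
\begin{equation}\label{listtest}
\ee(\ell(w,\tau)-t)_+\ge\Phi_t(w)-\eta\,.
\end{equation}

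\begin{lmm}\label{complete}
Suppose that $(\sigma,\sigma')$ satisfies every edge, and that $w$ gives every copy of each $u$ the label $\sigma(u)$. Then $\ell(w,\tau)\le B$ for every test $\tau$.
\end{lmm}
\begin{proof}
Consider round $i$, a label $b$, and the edge $e=(u,v_i)$ chosen for $b$. The entries appended for $b$ include one that agrees with $w$ if $\sigma(u)\in\pi_e^{-1}(b)$, and none otherwise. Since $\pi_e(\sigma(u))=\sigma'(v_i)$, the first case occurs exactly when $b=\sigma'(v_i)$. Thus each round contributes exactly one, and $\ell(w,\tau)\le X(w)=B$.
\end{proof}

Now let $w$ be any assignment. Let $\mu_u(a)$ be the fraction of the copies of $u$ to which $w$ gives the label $a$. For $v\in V$ and $b\in\Gamma$, put
\[
\nu_v(b):=\frac{1}{\deg(v)}\sum_{e=(u,v)}\ \sum_{a\in\pi_e^{-1}(b)}\mu_u(a)\,,\qquad m_v:=\sum_{b\in\Gamma}\nu_v(b)\,.
\]
Then $0\le m_v\le1$. For an integer $K\ge1$, say that $v$ is \emph{$K$-flat} if $\nu_v(b)\le1/K$ for every $b$.

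\begin{lmm}\label{flat}
Suppose that the instance has value at most $\delta$. Then for each round $i$,
\[
\ee(m_{v_i})=r(w)\,,\qquad \pp(v_i\text{ is not $K$-flat})\le K\delta\,.
\]
Moreover, condition on $v_1,\ldots,v_B$, and let $h\ge0$ be an integer such that the sum of $m_{v_i}$ over the rounds with $K$-flat $v_i$ is at least $h/K$. Then for $Y\sim\Bin(h,1/K)$ and every $t$,
\begin{equation}\label{compare}
\ee\bigl((X(w)-t)_+\mid v_1,\ldots,v_B\bigr)\ge\ee_Y\biggl(Y-\frac hK+\sum_{i=1}^Bm_{v_i}-t\biggr)_+\,.
\end{equation}
\end{lmm}
\begin{proof}
The number of copies of $u$ is proportional to $\deg(u)$, so
\[
\ee(m_{v_i})=\frac{1}{|F|}\sum_{u\in U}\deg(u)\sum_{a\in\Sigma}\mu_u(a)=r(w)\,.
\]
Give each $u$ the label $a$ with probability $\mu_u(a)$, and an arbitrary label with the remaining probability. Give each $v$ a label that maximizes $\nu_v$. The expected fraction of satisfied edges is at least $\ee(\max_b\nu_{v_i}(b))$. This quantity is therefore at most $\delta$, and Markov's inequality gives the second claim.

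Let $Z_{i,b}$ be the number of entries appended for the label $b$ in round $i$ that agree with $w$. Then $X(w)=\sum_{i,b}Z_{i,b}$. Given $v_1,\ldots,v_B$, the $Z_{i,b}$ are independent nonnegative integer-valued variables, and $Z_{i,b}$ has mean $\nu_{v_i}(b)\le1$. This mean is at most $1/K$ if $v_i$ is $K$-flat. So \eqref{compare} follows from Lemma \ref{app1} of the Appendix.
\end{proof}

We apply this comparison at the scale
\[
y:=\sqrt{L/B}\,,\qquad \Delta:=\frac{L}{\ln(1+y)}\,,\qquad f:=\frac{\min\{1,y\}}{16}\,.
\]
Since $\ln(1+y)\le y$, we have $\Delta\ge By=\sqrt{BL}$.

\begin{lmm}\label{overload}
Suppose that the instance has value at most $L^{-2}$. If $r(w)\ge1-f$, then $\Phi_{B+\Delta}(w)\ge M^{-78}$.
\end{lmm}
\begin{proof}
Take $K:=2\lceil6L\rceil$. As $M$ is large, $KL^{-2}\le1/16$. By Lemma \ref{flat} and Markov's inequality, each of the events
\[
\sum_{i=1}^B(1-m_{v_i})\le4Bf\,,\qquad |\{i: v_i\text{ is not $K$-flat}\}|\le B/4
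\]
has probability at least $3/4$. So both hold with probability at least $1/2$. Condition on $v_1,\ldots,v_B$ for which they do. Since $4Bf\le\min\{B/4,\Delta\}$, we have
\[
\sum_{i=1}^Bm_{v_i}\ge\max\{3B/4,\,B-\Delta\}\,,
\]
and the $K$-flat rounds contribute at least $B/2$ to this sum. We may thus apply \eqref{compare} with the integer $h:=KB/2$. Write $\lambda:=h/K=B/2$ and $k:=\lceil\lambda+2\Delta\rceil+1$. Then
\begin{equation}\label{tobin}
\Phi_{B+\Delta}(w)\ge\frac12\,\ee(Y-\lambda-2\Delta)_+\ge\frac12\,\pp(Y=k)\,.
\end{equation}
As $\Delta\ge\sqrt L\ge2$, we have $0\le k-\lambda\le3\Delta$.

Suppose first that $y\le1$. Then $\ln(1+y)\ge y\ln2$, so $\Delta\le\sqrt{BL}/\ln2\le B/\ln 2$. Consequently,
\[
\frac k\lambda\le1+\frac{6}{\ln2}\le K\,,\qquad
\frac{2(k-\lambda)^2}{\lambda}\le\frac{36\Delta^2}{B}\le\frac{36L}{(\ln2)^2}\le75L\,.
\]
Suppose next that $y>1$. Then $\Delta\ge By\ge B$, so $k\le4\Delta$, and
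\[
\frac k\lambda\le\frac{8\Delta}{B}=\frac{8y^2}{\ln(1+y)}\le12y^2\le\min\{K,\,(1+y)^4\}\,.
\]
Here we used $y^2\le L$ and $(1+y)^2\ge4y$. It follows that
\[
k\ln(k/\lambda)\le16\Delta\ln(1+y)=16L\,.
\]
In both cases $k\le K\lambda=h$. Also $h+1\le M^2$. Lemma \ref{app2} of the Appendix therefore gives $\pp(Y=k)\ge M^{-2}e^{-75L}=M^{-77}$. Substituting in \eqref{tobin} proves the lemma.
\end{proof}

We turn to the network. Put
\[
T:=2MND^2/\eta^2\,,\qquad W:=2M^2TN^2\,,\qquad P:=\{TN^2+1,\ldots,W\}^2\,.
\]
The elements of $\Omega:=[T]\times P$ are called \emph{sites}. Give the copy $j\in[N]$ the direction $d_j:=(j,j^2)$. Note that $p-sd_j\in[W]^2$ for every site $(s,p)$ and every $j$, and that
\begin{equation}\label{box}
|P|\ge(1-M^{-2})W^2\,.
\end{equation}
The routing instance is constructed as follows.
\begin{enumerate}[1.]
\item For each site $\omega$, draw an independent test $\tau_\omega$, and create a directed edge $e_\omega$ with two new endpoints. These are the \emph{shared edges}.
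\item For each $(j,x)\in[N]\times[W]^2$, create a new source and a new sink. They form the pair $(j,x)$.
\item For each pair $(j,x)$ and each $a\in\Sigma$, create a path $Q(j,x,a)$ from the source to the sink of $(j,x)$. It visits, in increasing order of $s$, the shared edges $e_\omega$ for which
\[
\omega=(s,x+sd_j)\in\Omega\quad\text{and}\quad(j,a)\in\tau_\omega\,.
\]
The source, these shared edges, and the sink are joined consecutively by \emph{links}. Each link is a directed path of length two through a new vertex, and belongs to $Q(j,x,a)$ alone.
\end{enumerate}
The number of vertices is at most $2|\Omega|+NW^2(2+M(T+1))$. This is at most $M^{C_0}$ for an absolute constant $C_0$, because $N$, $T$ and $W$ are bounded by fixed powers of $M$ that do not involve $B$. This defines $C_0$. Add isolated vertices to bring the total to exactly $n=M^{C_0}$.

\begin{lmm}\label{canonical}
For every outcome of the tests, the graph is acyclic, and the only paths from the source of $(j,x)$ to its sink are the paths $Q(j,x,a)$, $a\in\Sigma$.
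\end{lmm}
\begin{proof}
Place the source of $(j,x)$ at the point $(0,x)$, its sink at $(T+1,x+(T+1)d_j)$, and both endpoints of $e_\omega$ at $\omega$. A link of a pair $(j',x')$ then has displacement $(q,qd_{j'})$ for some integer $q\ge1$. The first coordinate increases along links, so the graph is acyclic.

Take a path from the source of $(j,x)$ to its sink. It alternates between links and shared edges. Let its links have displacements $(q_i,q_id_{j_i})$. Adding these gives
\[
\sum_iq_i=T+1\,,\qquad\sum_iq_ij_i=(T+1)j\,,\qquad\sum_iq_ij_i^2=(T+1)j^2\,.
\]
Hence $\sum_iq_i(j_i-j)^2=0$, and $j_i=j$ for all $i$. The path therefore stays on the line $\{(s,x+sd_j)\}$, and all its links belong to the pair $(j,x)$.

Let its first link belong to $Q(j,x,a)$. Whenever the path reaches a shared edge $e_\omega$ by a link of $Q(j,x,a)$, we have $(j,a)\in\tau_\omega$. A test contains at most one entry for each copy. So the only link of the pair $(j,x)$ that leaves $e_\omega$ also belongs to $Q(j,x,a)$. By induction the path is $Q(j,x,a)$.
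\end{proof}

By Lemma \ref{canonical}, a routing is the same thing as a map
\[
\rho:[N]\times[W]^2\to\Sigma\cup\{\bot\}\,.
\]
The set of these maps does not depend on the tests. Let $r(\rho)$ be the fraction of pairs served by $\rho$. At each site $\omega=(s,p)$, the routing induces the assignment
\[
w^\rho_\omega(j):=\rho(j,\,p-sd_j)\,,
\]
and the load of $e_\omega$ is exactly $\ell(w^\rho_\omega,\tau_\omega)$. Every other edge has load at most one. For fixed $s$ and $j$, the points $p-sd_j$ with $p\in P$ are distinct elements of $[W]^2$. By \eqref{box} they omit at most a fraction $M^{-2}$ of that set. Therefore
\begin{equation}\label{served}
\frac1{|\Omega|}\sum_{\omega\in\Omega}r(w^\rho_\omega)\ge r(\rho)-M^{-2}\,.
\end{equation}
The assignments at different sites may be entirely different. This does no harm, because Lemma \ref{overload} applies to each of them separately.

\begin{lmm}\label{uniform}
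Fix $t\ge0$. With probability at least $3/4$ over the tests, every routing $\rho$ that satisfies
\begin{equation}\label{crit}
\frac1{|\Omega|}\sum_{\omega\in\Omega}\Phi_t(w^\rho_\omega)>2\eta
\end{equation}
has congestion greater than $t$.
\end{lmm}
\begin{proof}
Fix a map $\rho$ satisfying \eqref{crit}. The assignments $w^\rho_\omega$ are then deterministic. So the variables $(\ell(w^\rho_\omega,\tau_\omega)-t)_+$ are independent, and they take values in $[0,D]$. By \eqref{listtest}, their average has expectation greater than $\eta$. If the congestion is at most $t$, this average is zero. By Hoeffding's inequality \cite{hoeffding63} and the bound $|\Omega|\ge TW^2/2$, that has probability at most
\[
\exp(-2\eta^2|\Omega|/D^2)\le\exp(-2MNW^2)\,.
\]
There are at most $(M+1)^{NW^2}\le\exp(MNW^2)$ maps $\rho$. A union bound leaves a failure probability of at most $\exp(-MNW^2)\le1/4$.
\end{proof}

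It remains to put the lemmas together.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Use Theorem \ref{lc} with $\gamma=2$, and set $c:=1/(256C_0)$.

Suppose that the Label Cover instance has value $1$, and let $w$ be the assignment in Lemma \ref{complete}. The complete routing $\rho(j,x):=w(j)$ induces $w$ at every site, so it has congestion at most $B$. Thus case (a) holds for every outcome of the tests.

Suppose instead that the value is at most $L^{-2}$, and let $r(\rho)\ge1-f/4$. Since $B\le M$, we have $f\ge1/(16\sqrt M)$, and so $M^{-2}\le f/4$. By \eqref{served}, the average of $1-r(w^\rho_\omega)$ over the sites is at most $f/2$. Hence $r(w^\rho_\omega)\ge1-f$ for at least half of the sites. Lemma \ref{overload} shows that
\[
\frac1{|\Omega|}\sum_{\omega\in\Omega}\Phi_{B+\Delta}(w^\rho_\omega)\ge\frac12M^{-78}>2\eta\,.
\]
By Lemma \ref{uniform}, with probability at least $3/4$,
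\begin{equation}\label{nocase}
\text{every $\rho$ with $r(\rho)\ge1-\frac{\min\{1,y\}}{64}$ has congestion greater than $B+\Delta$.}
\end{equation}
Now $\ln n=C_0L$. Therefore $\sqrt{(\ln n)/B}=\sqrt{C_0}\,y$, and \eqref{delta} gives $\Delta_n(B)\le C_0\Delta$. So \eqref{nocase} implies case (b).

The construction only makes uniform choices from sets of polynomial size, so it runs in expected polynomial time. Suppose that a deterministic polynomial-time algorithm accepts in case (a) and rejects in case (b). Run it on our instance, and accept outright if the construction exceeds ten times its expected running time. Instances of value $1$ are always accepted, and instances of value at most $L^{-2}$ are rejected with probability at least $3/4-1/10$. Thus $\NP\subseteq\mathsf{coRP}$, which implies $\NP=\ZPP$. A bounded-error algorithm gives $\NP\subseteq\mathsf{BPP}$ in the same way, and this implies $\NP=\RP$.
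\end{proof}

\section{Proofs of Theorem \ref{thru} and Corollary \ref{epscor}}\label{corsec}

\begin{proof}[Proof of Theorem \ref{thru}]
Use the construction and notation of Section \ref{proofsec}, with $\gamma=2+2/\alpha$ in Theorem \ref{lc}. The constants $C_0$ and $c$ do not depend on $\gamma$. Value $1$ gives case (a) as before. It suffices to show that value at most $\delta:=L^{-\gamma}$ gives case (c) with probability at least $3/4$.

Suppose first that $y<2$. Since $\delta\le L^{-2}$, statement \eqref{nocase} holds with probability at least $3/4$. It shows that a routing with congestion at most $B$ serves a fraction less than
\[
1-\frac{\min\{1,y\}}{64}\le e^{-y/128}\,.
\]
Since $\Lambda_n(B)=\max\{C_0y^2,\sqrt{C_0}\,y\}\le2C_0y$, this is at most $\exp(-c\Lambda_n(B))$.

Now suppose that $y\ge2$, that is, $B\le L/4$. Put $\theta:=e^{-L/B}\ge1/M$ and $K:=\lceil4/\theta\rceil\le5/\theta$. The lower bound on $B$ gives, for large $M$,
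\[
\frac LB\le\frac{\ln(C_0L)}{\alpha C_0}\le\frac{\ln L}{\alpha}\,.
\]
Thus $\theta\ge L^{-1/\alpha}$, and $K\delta\le5\theta L^{-2}\le\theta/4$.

Let $w$ be an assignment with $r(w)\ge\theta$. By Lemma \ref{flat}, $m_{v_i}$ has mean at least $\theta$. It lies in $[0,1]$, so $\pp(m_{v_i}\ge\theta/2)\ge\theta/2$. By the same lemma, $v_i$ fails to be $K$-flat with probability at most $\theta/4$. Hence, with probability at least $(\theta/4)^B$, every $v_i$ is $K$-flat and has $m_{v_i}\ge\theta/2$. On this event,
\[
\sum_{i=1}^Bm_{v_i}\ge\frac{B\theta}{2}\ge\frac{2B}{K}\ge\frac{B+1}{K}\,.
\]
Apply \eqref{compare} with $h=B+1$ and $t=B$. Its right side is at least $\pp(Y=B+1)=K^{-(B+1)}$. Therefore
\begin{equation}\label{smallcap}
\Phi_B(w)\ge(\theta/4)^B(\theta/5)^{B+1}\ge(\theta/5)^{3B}=M^{-3}5^{-3B}\ge M^{-8}\,.
\end{equation}

Let $r(\rho)\ge3\theta$. By \eqref{served}, the average of $r(w^\rho_\omega)$ is at least $2\theta$. So $r(w^\rho_\omega)\ge\theta$ for at least a fraction $\theta\ge1/M$ of the sites. By \eqref{smallcap}, the average of $\Phi_B(w^\rho_\omega)$ is at least $M^{-9}>2\eta$. Lemma \ref{uniform} now shows that, with probability at least $3/4$, every routing with congestion at most $B$ serves a fraction less than
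\[
3\theta\le e^{-L/(2B)}=\exp\bigl(-\Lambda_n(B)/(2C_0)\bigr)\le\exp(-c\Lambda_n(B))\,.
\]
The first inequality here uses $L/B\ge4$. This is case (c). The consequences for $\NP$ follow as in the proof of Theorem \ref{mainthm}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{epscor}]
If $B\ge100\ve^{-2}\ln n$, then $\Lambda_n(B)\le\ve/10$ and
\[
6\Delta_n(B)\le\frac{6\sqrt{B\ln n}}{\ln2}\le\ve B\,.
\]
Both positive claims follow from Lemma \ref{app3}.

If $B\le(c^2/4)\ve^{-2}\ln n$, then $c\Delta_n(B)\ge c\sqrt{B\ln n}\ge2\ve B$. So an algorithm for the first task would distinguish (a) from (b). Also $\exp(-c\Lambda_n(B))\le e^{-2\ve}\le1-\ve$. So an algorithm for the second task would distinguish (a) from (c).
\end{proof}

\appendix
\setcounter{section}{1}
\setcounter{thm}{0}
\setcounter{equation}{0}
\section*{Appendix}
The three facts below are standard, and are included so that the constants used above can be checked. The first is a form of Hoeffding's comparison theorem for independent trials \cite{hoeffding56}. The last is the usual analysis of randomized rounding \cite{rt87, rag88}.

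\begin{lmm}\label{app1}
Let $Z_1,\ldots,Z_m$ be independent, bounded, nonnegative integer-valued random variables with means $p_1,\ldots,p_m\le1$. Let $K\ge1$ and $h\ge0$ be integers such that the means not exceeding $1/K$ have sum at least $h/K$. If $Y\sim\Bin(h,1/K)$, then for every convex $\varphi:\mathbb{R}\to\mathbb{R}$,
\[
\ee\,\varphi\biggl(\sum_{i=1}^mZ_i\biggr)\ge\ee\,\varphi\biggl(Y-\frac hK+\sum_{i=1}^mp_i\biggr)\,.
\]
\end{lmm}
\begin{proof}
For real $x$ and an integer $z\ge0$, convexity gives
\[
\varphi(x+z)\ge\varphi(x)+z(\varphi(x+1)-\varphi(x))\,,
\]
with equality when $z\in\{0,1\}$. So replacing the $Z_i$, one at a time, by Bernoulli variables with the same means does not increase the left side.

If $\xi$ and $\xi'$ are independent Bernoulli variables with means $p$ and $p'$, then $\ee\,\varphi(x+\xi+\xi')$ equals
\[
\varphi(x)+(p+p')(\varphi(x+1)-\varphi(x))+pp'(\varphi(x+2)-2\varphi(x+1)+\varphi(x))\,.
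\]
This does not increase when $p$ and $p'$ are moved apart with their sum fixed. As long as two means lie in $(0,1/K)$, move them apart until one reaches $0$ or $1/K$. At the end, at most one mean lies in $(0,1/K)$, so at least $h$ of them equal $1/K$. Keep $h$ such variables, and replace the others by their means using Jensen's inequality.
\end{proof}

\begin{lmm}\label{app2}
Let $Y\sim\Bin(h,1/K)$ with $h\ge1$ and $K\ge2$, and let $\lambda:=h/K$. For every integer $k\in[\lambda,h]$,
\[
\pp(Y=k)\ge\frac1{h+1}\exp\biggl(-\min\biggl\{\frac{2(k-\lambda)^2}{\lambda},\ k\ln\frac k\lambda\biggr\}\biggr)\,.
\]
\end{lmm}
\begin{proof}
A variable $Y'\sim\Bin(h,k/h)$ has mode $k$, so $\pp(Y'=k)\ge1/(h+1)$. Also $\pp(Y=k)=e^{-H}\pp(Y'=k)$, where
\[
H:=k\ln\frac k\lambda+(h-k)\ln\frac{h-k}{h-\lambda}\,,
\]
with the convention $0\ln0=0$. The second term is nonpositive, which gives one bound. Applying $\ln z\le z-1$ to both terms gives
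\[
H\le\frac{h(k-\lambda)^2}{\lambda(h-\lambda)}\le\frac{2(k-\lambda)^2}{\lambda}\,,
\]
which is the other.
\end{proof}

\begin{lmm}\label{app3}
Let $n\ge2$ and $1\le B\le n$. There are randomized polynomial-time algorithms with the following guarantees.
\begin{enumerate}[(i)]
\item If $\opt\le B$, the first finds a complete routing with congestion at most $B+6\Delta_n(B)$ with probability at least $1-1/n$.
\item The second finds a routing with congestion at most $B$ whose expected number of served pairs is at least $e^{-10\Lambda_n(B)}$ times the maximum.
\end{enumerate}
\end{lmm}
\begin{proof}
If $S$ is a sum of independent Bernoulli variables with $\ee(S)\le\mu\le x$, the Chernoff bound states that
\begin{equation}\label{chernoff}
\pp(S\ge x)\le\exp\bigl(-x\ln(x/\mu)+x-\mu\bigr)\,.
\end{equation}

For (i), compute a fractional routing with congestion at most $B$, decompose it into simple paths, and draw one path for each pair independently. Take $\mu=B$ and $x=B+6\Delta_n(B)$ in \eqref{chernoff}. Since $(1+z)\ln(1+z)-z\ge\frac z2\ln(1+z)$ for $z\ge0$, and $\Delta_n(B)/B\ge\sqrt{(\ln n)/B}$, a given edge has load at least $x$ with probability at most
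\[
\exp\bigl(-3\Delta_n(B)\ln(1+6\Delta_n(B)/B)\bigr)\le n^{-3}\,.
\]
There are at most $n^2$ edges.

For (ii), write $\Lambda=\Lambda_n(B)$ and $t=9\Lambda$. Compute an optimal fractional routing with capacity $B$, decompose it into simple paths, and multiply it by $e^{-t}$. Independently for each pair, draw at most one path with these probabilities. Then discard every path that has an edge used by at least $B$ other drawn paths. What remains has congestion at most $B$. Condition on the path drawn for one pair. By \eqref{chernoff} with $\mu=Be^{-t}$ and $x=B$, a given edge causes it to be discarded with probability at most
\[
\exp\bigl(-B(t-1+e^{-t})\bigr)\le\exp\bigl(-B\min\{t,t^2\}/3\bigr)\le n^{-3}\,,
\]
because $\min\{\Lambda,\Lambda^2\}=(\ln n)/B$. The path has fewer than $n$ edges, so it survives with probability at least $1-n^{-2}\ge e^{-\Lambda}$. The claim follows by linearity of expectation.
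\end{proof}

\end{document}
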